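# A Stabilized Finite Element Method for Rough Solutions of the Cubic Schrödinger Equation: Unstructured Meshes and Curved Geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cubic Schrödinger equation on a closed Riemannian manifold of dimension at most three, or on a convex polygon. It is discretized in space by continuous finite elements of degree $p$ on an arbitrary quasi uniform mesh, with an imaginary penalty on the derivative jumps.

We prove that the discrete flow satisfies bilinear Strichartz estimates, uniformly in the mesh, with the same regularity threshold $\sigma_M$ as the exact flow. For $H^s$ solutions with $\sigma_M<s\le p+1$ the $L^2$ error is $O(h^{sp/(p+1)})$, and this order is sharp. The result covers $s>0$ on the flat two-torus, $s>1/4$ on the sphere, and $s>1/2$ on the flat three-torus.

## 1 Introduction

The cubic Schrödinger equation on a compact manifold is well posed for data that are far from bounded. Bourgain [3] reached $H^s$, $s>0$, on the two dimensional torus, and Burq, Gérard, and Tzvetkov [7] reached $s>1/4$ on the sphere. Below these thresholds the flow is not uniformly continuous. Both results rest on bilinear Strichartz estimates, whose proofs use the arithmetic of the eigenvalues. An unstructured mesh destroys this arithmetic. Our purpose is to show that a stabilized finite element method nevertheless converges in the whole range.

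Dispersive estimates for numerical schemes have mainly been obtained by Fourier analysis in space. Ignat and Zuazua [13, 14] showed that they fail for the standard difference scheme on an infinite uniform grid, and restored them by filtering, two-grid methods, or viscosity. On the line they obtained the order $h^{s/2}$. Hong, Kwak, Nakamura, and Yang [12] treated finite energy data on the uniform periodic grid in two dimensions. Discrete Bourgain spaces give convergence of filtered Fourier methods on flat tori for $s>\max(0,d/2-1)$ [15, 16, 17]; see [10] for recent improvements in one dimension. The finite element estimates in [1, 11] require at least $H^2$ regularity, and the recent low regularity analysis [9] concerns wave equations. We know of no earlier mesh-uniform bilinear estimate on general meshes, and of no convergence result reaching the threshold on a curved manifold.

We prove the discrete bilinear estimate in Theorem 3.1, convergence with order $sp/(p+1)$ in Theorem 3.2, and sharpness of this order in Theorem 4.1. The data may be large and no filter is used. On flat tori, Fourier methods have the higher spatial order $s$, which our order approaches as $p$ grows.

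The imaginary jump penalty is known from the Helmholtz equation [19, 20]. As in [5], we use the imaginary part of the form to control the stabilization, and elementwise integration by parts to exploit that control. We obtain an inf-sup condition, uniform in the mesh size and the frequency, in a norm that the Laplace transform turns into a Bourgain norm. The arithmetic is then needed only for the exact operator. A second difficulty is that the scheme does not commute with spatial frequency projections. We therefore measure the regularity of the discrete solution by translations in time.

Time is kept continuous, and the geometry and all integrals are exact. The mesh size is assumed small enough. Generic constants $C$ may depend on the domain, the degree, the penalty parameter, the mesh regularity, and fixed exponents and time intervals, but not on $h$.

Section 2 introduces the problem and the method, Section 3 contains the stability and error analysis, and Section 4 gives two examples on sharpness.

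## 2 Model Problem and Finite Element Method

### 2.1 The Continuous Problem

Let $M$ be a smooth closed connected Riemannian manifold of dimension $d\le3$, or a convex polygon in $\mathbb R^2$ with Dirichlet conditions. Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the complex $L^2(M)$ product and norm, and set
$$
A=1-\Delta,\qquad a(v,w)=(\nabla v,\nabla w)+(v,w),\qquad \|v\|_s=\|A^{s/2}v\|,\qquad H^s=D(A^{s/2}).
$$
We consider
$$
i\partial_tu=Au+g(u),\qquad u(0)=u_0,\qquad g(u)=\pm|u|^2u. \tag{2.1}
$$
Multiplication by $e^{it}$ removes the constant in $A$, both here and in the method below.

Spatial frequency always refers to the spectrum of $\sqrt A$. Let $\sigma_M$ be the infimum of all $\sigma\ge\max(0,d/2-1)$ such that
$$
\|e^{-itA}\phi\;e^{-itA}\psi\|_{L^2((0,1)\times M)}\le C\min(N,N')^\sigma\|\phi\|\|\psi\| \tag{2.2}
$$
whenever $N,N'\ge1$ are dyadic and $\phi,\psi$ have frequencies in $[N,2N)$ and $[N',2N')$. The following values are known.

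| $M$ | $\sigma_M$ | Reference |
|---|---|---|
| Rectangular flat torus | $\max(0,d/2-1)$ | [3, 4] |
| $S^2$ | $1/4$ | [7] |
| $S^3$ | $1/2$ | [8] |
| Any closed manifold | $\le(d-1)/2$ | [6] |
| Any polygon | $\le1/2$ | [2] |

In particular, $\sigma_M\le1$ in all cases.

### 2.2 Bourgain Spaces

With $\hat v(\omega)=(2\pi)^{-1/2}\int e^{i\omega t}v(t)\,dt$ and $\langle x\rangle=(1+x^2)^{1/2}$, define
$$
\|v\|_{X^{s,b}}=\|A^{s/2}\langle A-\omega\rangle^b\hat v\|_{L^2(\mathbb R\times M)}=\|e^{itA}v\|_{H^b(\mathbb R;H^s)},\qquad X^b=X^{0,b}.
$$
These spaces form an interpolation scale. They inherit the following properties from $H^b(\mathbb R)$.

* $X^{1/4}\subset L^4_tL^2_x$, and $X^b\subset L^\infty_tL^2_x$ for $b>1/2$.
* Multiplication by a function in $C_c^\infty(\mathbb R)$ is bounded. For $|b|<1/2$, so is multiplication by the indicator of a time interval, uniformly in the interval.
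* For $b>1/2$, every $v\in X^b$ is a superposition of modulated free waves,
$$
v=\int e^{-i\nu t}e^{-itA}\psi_\nu\,d\nu,\qquad \int\|\psi_\nu\|\,d\nu\le C\|v\|_{X^b}. \tag{2.3}
$$

By an *$H^s$ solution* on an open interval $I$ we mean a solution of (2.1) such that, for some $b_0\in(1/2,1]$, we have $\chi u\in X^{s,b_0}$ for all $\chi\in C_c^\infty(I)$.

On a closed manifold every $u_0\in H^s$, $s>\sigma_M$, generates a unique local solution of this kind. For small data it exists on $(-1,2)$ and satisfies $\|\chi u\|_{X^{s,b_0}}\le C_\chi\|u_0\|_s$; see [3], [7, Section 2], and [8]. On a polygon, the Strichartz estimates of [2] and the usual contraction argument give such solutions for $1/2<s\le1$.

### 2.3 The Finite Element Method

Let $\mathcal K_h$ be a conforming triangulation of $M$ with mesh size $h$ and interior faces $\mathcal F_h$. Each element $K$ is the image of a shape regular flat simplex of diameter comparable to $h$. The element maps are compatible across faces, and they and their inverses have uniformly bounded derivatives up to order $p+1$. Examples are all quasi uniform affine meshes of a flat torus or polygon, and closest point lifts of quasi uniform surface triangulations.

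Let $V_h\subset H^1$ be the complex Lagrange space of degree $p\ge1$, with $p=1$ for the polygon. Let $I_h$ be the nodal interpolant and $P_h$ the $L^2$ projection. The stabilization is
$$
j(v,w)=\sum_{F\in\mathcal F_h}\sum_{k=1}^ph^{2k-1}([\nabla^kv],[\nabla^kw])_F,\qquad |v|_j^2=j(v,v),
$$
where $[\cdot]$ denotes the jump across $F$.

Fix any $\gamma>0$. The method reads: find $u_h(t)\in V_h$ with $u_h(0)=P_hu_0$ and
$$
i(\partial_tu_h,v)=a(u_h,v)-i\gamma j(u_h,v)+(g(u_h),v)\qquad\forall v\in V_h. \tag{2.4}
$$
Taking $v=u_h$ gives
$$
\|u_h(t)\|^2+2\gamma\int_0^t|u_h|_j^2=\|P_hu_0\|^2. \tag{2.5}
$$
Hence (2.4) has a unique solution for all $t\ge0$. We denote by $E_h(t)$ the contraction semigroup on $V_h$ obtained for $g=0$.

## 3 A Priori Error Estimates

For $\eta\ge1$ and $\theta>0$ we use the notation
$$
\|v\|_{b,\eta}=\|e^{-\eta t}v\|_{X^b},\qquad v_\theta=v(\cdot-\theta),\qquad D_\theta v=v-v_\theta,\qquad L=A-i\partial_t.
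$$
Constants that may depend on $\eta$ are written $C_\eta$.

### 3.1 Multiplier Estimates

For $N\ge1$, cover $M$ with bounded overlap by shape regular sets $\Omega_i$ of diameter comparable to $1/N$. Elliptic regularity and the scaled embedding $H^2\subset L^\infty$ give
$$
\sum_i\|v\|_{L^\infty(\Omega_i)}^2\le CN^d\|v\|^2\qquad\text{if $v$ has frequencies at most $2N$.} \tag{3.1}
$$

Given $b<1/2$, we define the multiplier norm
$$
\|y\|_{\mathcal M}=\sup_{v\ne0}\frac{\|yv\|_{L^2(\mathbb R\times M)}}{\|v\|_{X^b}}.
$$
It is monotone in $|y|$ and invariant under time translations. By duality and the Cauchy–Schwarz inequality,
$$
|f|\le|y|^2\sum_l|v_l|\quad\Longrightarrow\quad\|f\|_{-b,\eta}\le\|y\|_{\mathcal M}^2\sum_l\|v_l\|_{b,\eta}. \tag{3.2}
$$
The next lemma is a variant of the argument in [7, Section 2].

**Lemma 3.1.** *If $\sigma>\sigma_M$ and $b<1/2$ is close enough to $1/2$, then $\|y\|_{\mathcal M}\le C\|y\|_{X^{\sigma,b}}$.*

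**Proof.** Fix $\sigma'\in(\sigma_M,\sigma)$. Let $\phi$ have frequencies in $[N,2N)$, and decompose an arbitrary $\psi$ into dyadic pieces $\psi_{N'}$. Choose a Schwartz function $\rho$ with $|\rho|\ge1$ on $[0,1]$ and $\hat\rho$ supported in $[-1,1]$.

For $N'\ge2N$ the products $\rho\,e^{-itA}\phi\,e^{-itA}\psi_{N'}$ have time frequencies in $[N'^2,6N'^2]$, so they are almost orthogonal. There are $O(\log2N)$ other pieces. Thus (2.2) holds for arbitrary $\psi$, with the factor $N^{\sigma'}\log2N$.

Using (2.3) and a partition of unity in time, we obtain for $y$ with frequencies in $[N,2N)$ and any $\beta>1/2$
$$
\|yv\|_{L^2}\le CN^{\sigma'}\log(2N)\|y\|_{X^\beta}\|v\|_{X^\beta}.
$$
By (3.1) we also have
$$
\|yv\|_{L^2}\le\|y\|_{L^4L^\infty}\|v\|_{L^4L^2}\le CN^{d/2}\|y\|_{X^{1/4}}\|v\|_{X^{1/4}}.
$$
Interpolate, giving the second bound a weight so small that the power of $N$ stays below $\sigma$. Then take $\beta$ so close to $1/2$ that the interpolated index is below $1/2$. Summation over $N$ proves the claim. $\square$

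We now fix the parameters. Given $\sigma_M<s\le p+1$ and $b_0\in(1/2,1]$, let
$$
\alpha=\frac{sp}{p+1},\qquad r=\min(s/2,b_0),\qquad\sigma_M<\sigma<2r,\qquad\kappa=\alpha\Big(1-\frac\sigma{2r}\Big).
$$
Such a $\sigma$ exists because $\sigma_M\le1$, and we have $0<\kappa\le s-\sigma$. Choose $b\in(3/8,1/2)$ so close to $1/2$ that Lemma 3.1 applies and, with $\epsilon=1-2b$,
$$
1-b\le b_0,\qquad(\kappa-2\epsilon)(1-4\epsilon)-6\epsilon\ge\kappa/2. \tag{3.3}
$$

### 3.2 Interpolation and Stabilization Estimates

Let $Q$ be the spectral projection onto frequencies at most $1/h$, and let $B=A^{1/2}\min(1,h^2A)^{p/2}$. Then
$$
\|Bv\|^2=h^{2p}\|Qv\|_{p+1}^2+\|(1-Q)v\|_1^2\le\|v\|_1^2.
$$
The operator $B$ commutes with $A$, and it measures both the approximation error and the stabilization.

**Lemma 3.2.** *For $v,w\in H^1$,*
$$
h^{-1}\|v-P_hv\|+\|v-P_hv\|_1\le C\|Bv\|, \tag{3.4}
$$
$$
|a(v-P_hv,w)|\le C\|Bv\|\|Bw\|. \tag{3.5}
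$$
*For $v\in V_h$,*
$$
\sum_K\|(1-Q)v\|_{L^\infty(K)}^2\le Ch^{2-d}\|Bv\|^2, \tag{3.6}
$$
$$
|v|_j\le C\|Bv\|,\qquad\|Bv\|\le C(|v|_j+h^p\|v\|). \tag{3.7}
$$

**Proof.** Put $q=Qv$. The standard interpolation estimate for $q$ gives
$$
h^{-1}\|v-I_hq\|+\|v-I_hq\|_1\le C\|Bv\|. \tag{3.8}
$$
Together with the inverse inequality this proves (3.4).

For (3.5), the contribution of $(1-Q)w$ is bounded by (3.4). The remaining part is
$$
|(v-P_hv,(1-P_h)AQw)|\le Ch^2\|Bv\|\|BAQw\|\le C\|Bv\|\|Bw\|.
$$

Now let $v\in V_h$ and write $v-q=(v-I_hq)+(I_hq-q)$. Apply inverse inequalities and (3.8) to the first term, and local interpolation estimates to the second. Since $q$ has no jumps, we obtain (3.6), the first bound in (3.7), and
$$
\|v-q\|_{p,h}\le Ch^{1-p}\|Bv\|, \tag{3.9}
$$
where $\|\cdot\|_{k,h}$ is the elementwise $H^k$ norm.

For the second bound in (3.7), let $\varphi=A^{-p-1}B^2v$. The spectral theorem gives
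$$
\|Bv\|^2=a(v,A^p\varphi),\qquad\|\varphi\|_n\le h^{2p+1-n}\|Bv\|\quad(p+1\le n\le2p+1).
$$
Integrate by parts $p$ times on each element, moving derivatives onto $v$. The volume terms are bounded by $C\|v\|_{p+1,h}\|\varphi\|_{p+1}$. Each face term pairs $[\nabla^kv]$, $1\le k\le p$, with derivatives of $\varphi$ of order at most $2p+1-k$. By the trace inequality, the $L^2$ norm of these derivatives over all faces is at most
$$
C\big(h^{-1/2}\|\varphi\|_{2p+1-k}+h^{1/2}\|\varphi\|_{2p+2-k}\big)\le Ch^{k-1/2}\|Bv\|.
$$
On the polygon only the trace of $A\varphi\in H^1_0$ occurs, so there is no boundary term and no higher regularity is needed. We conclude that
$$
\|Bv\|\le C(|v|_j+h^p\|v\|_{p+1,h}).
$$

In element coordinates $v$ has degree $p$, so $\|v\|_{p+1,h}\le C\|v\|_{p,h}$. By (3.9) and the inequality $\|q\|_p\le\delta\|q\|_{p+1}+C_\delta\|q\|$,
$$
h^p\|v\|_{p+1,h}\le C(h+\delta)\|Bv\|+C_\delta h^p\|v\|.
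$$
For small $\delta$ and $h$ the first term is absorbed. $\square$

We note that (3.4) and (3.7) imply $|P_hv|_j+\|BP_hv\|\le C\|Bv\|$ for $v\in H^1$.

### 3.3 Stability of the Linear Problem

For $\zeta=\omega+i\eta$, $\eta\ge1$, define the Helmholtz form and norm
$$
\mathcal A_\zeta(w,v)=a(w,v)-\zeta(w,v)-i\gamma j(w,v),\qquad|||v|||_\zeta^2=\big\||A-\zeta|^{1/2}v\big\|^2+\|Bv\|^2.
$$

**Lemma 3.3.** (Inf-sup condition) *With $C$ independent of $h$ and $\zeta$,*
$$
|||w|||_\zeta\le C\sup_{0\ne v\in V_h}\frac{|\mathcal A_\zeta(w,v)|}{|||v|||_\zeta}\qquad\forall w\in V_h.
$$

**Proof.** We first show that $P_h$ is bounded in this norm. For $v\in H^1$,
$$
|||v-P_hv|||_\zeta^2\le2\|v-P_hv\|_1^2+|\zeta|\|v-P_hv\|^2.
$$
The first term is controlled by (3.4), and so is the second if $|\zeta|\le2h^{-2}$. If $|\zeta|>2h^{-2}$, then $|\zeta|\le2|A-\zeta|$ on the range of $Q$, and $|\zeta|\le|A-\zeta|+B^2$ on its complement. The second term is then at most $|\zeta|\|v\|^2\le2|||v|||_\zeta^2$.

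Let $S$ denote the supremum in the lemma. The imaginary part of the form and (3.7) give
$$
\|Bw\|^2\le C(\eta\|w\|^2+\gamma|w|_j^2)=C|\operatorname{Im}\mathcal A_\zeta(w,w)|\le CS\,|||w|||_\zeta.
$$
Next let $v=(A-\zeta)|A-\zeta|^{-1}w$. Then $\|Bv\|=\|Bw\|$ and $|||v|||_\zeta=|||w|||_\zeta$. Since $(w,v-P_hv)=0$, Lemma 3.2 yields
$$
\begin{aligned}
\big\||A-\zeta|^{1/2}w\big\|^2&=a(w,v)-\zeta(w,v)\\
&=\mathcal A_\zeta(w,P_hv)+a(w,v-P_hv)+i\gamma j(w,P_hv)\\
&\le CS\,|||w|||_\zeta+C\|Bw\|^2.
\end{aligned}
$$
Combining the two bounds completes the proof. $\square$

Let $G_hf=i\int_{-\infty}^tE_h(t-t')P_hf(t')\,dt'$. This is the causal solution $w$ of
$$
-i(\partial_tw,v)+a(w,v)-i\gamma j(w,v)=(f,v)\qquad\forall v\in V_h. \tag{3.10}
$$
It commutes with time translations. For $V_h$-valued functions we write
$$
\|w\|_Z=\|w\|_{b,\eta}+\|Bw\|_{0,\eta}.
$$

**Lemma 3.4.** *With $C$ independent of $h$ and $\eta$,*
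$$
\|G_hf\|_Z\le C\eta^{b-1/2}\|f\|_{-b,\eta},\qquad\sup_te^{-\eta t}\|G_hf(t)\|\le C\|f\|_{-b,\eta}, \tag{3.11}
$$
$$
\|1_{t\ge0}E_h(t)P_h\phi\|_Z\le C\|\phi\|. \tag{3.12}
$$

**Proof.** By density we may take $f\in C_c^\infty(\mathbb R;L^2)$. The transform of $w=G_hf$ satisfies $\mathcal A_\zeta(\hat w(\zeta),v)=(\hat f(\zeta),v)$. Moreover,
$$
|A-\zeta|\ge\max(\eta,\langle A-\omega\rangle),\quad\text{so that}\quad\|\langle A-\omega\rangle^bv\|\le\eta^{b-1/2}|||v|||_\zeta. \tag{3.13}
$$
Lemma 3.3 and Plancherel's theorem give the first bound in (3.11).

Testing (3.10) with $e^{-2\eta t}w$ and taking imaginary parts gives
$$
e^{-2\eta t}\|w(t)\|^2\le2\Big|\int_{-\infty}^te^{-2\eta t'}(f,w)\,dt'\Big|. \tag{3.14}
$$
Sharp time cutoffs are bounded on $X^b$, so the right hand side is at most $C\|f\|_{-b,\eta}\|w\|_{b,\eta}$. This proves the second bound.

In (3.12), the term containing $B$ is controlled by (2.5) and (3.7). For the other term we use duality. The forms are real and symmetric, so $E_h(t)^*v=\overline{E_h(t)\bar v}$. The map $f\mapsto\check f=\overline{f(-\,\cdot)}$ is an isometry of $X^{-b}$. Therefore
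$$
\Big|\int_0^\infty(e^{-\eta t}E_h(t)P_h\phi,f)\,dt\Big|\le\|\phi\|\,\|G_h(e^{\eta t}\check f)(0)\|\le C\|\phi\|\|f\|_{X^{-b}}.\qquad\square
$$

### 3.4 Error Estimates for the Linear Problem

Fix $T_1>2$. For $v\in X^{1-b}$ and $J=[t_1,t_2)\subset[0,T_1]$, the function $U=1_Jv$ satisfies
$$
LU=1_JLv-i\delta_{t_1}v(t_1)+i\delta_{t_2}v(t_2). \tag{3.15}
$$
For such functions and their sums, define the finite element approximation $\Pi_hU=G_hLU$ and the error seminorm
$$
\mathcal E(U)=\|\Pi_hU-U\|_{b,\eta}+\|B\Pi_hU\|_{0,\eta}+\sup_te^{-\eta t}\|(\Pi_hU-U)(t)\|.
$$

**Lemma 3.5.** *Suppose that $z$ vanishes for $t\ge T_1-2$ and that*
$$
\|z\|_{X^{s,1-b}}\le1,\qquad\|D_\theta z\|_{X^{1-b}}\le\theta^r\quad(0<\theta\le2). \tag{3.16}
$$
*Then $U=1_{t\ge0}z$ satisfies*
$$
\mathcal E(U)\le C_\eta h^\alpha,\qquad\mathcal E(D_\theta U)\le C_\eta\theta^r\quad(h^2\le\theta\le2).
$$

**Proof.** By (3.15) and Lemma 3.4,
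$$
\mathcal E(1_Jv)\le C_\eta\|v\|_{X^{1-b}}. \tag{3.17}
$$
We next prove the consistency bound
$$
\mathcal E(1_Jv)\le C_\eta(|J|^{1/2}+h)\|Bv\|_{X^{1-b}}\qquad\text{if }v=Qv. \tag{3.18}
$$
Put $W=1_Jv$. The function $\xi=\Pi_hW-P_hW$ solves (3.10) with right hand side
$$
\varphi\mapsto a(W-P_hW,\varphi)+i\gamma j(P_hW,\varphi).
$$
By Lemma 3.2 this is bounded by $C\|BW\|\|B\varphi\|$. Lemma 3.3 and (3.14) then give
$$
\|\xi\|_Z+\sup_te^{-\eta t}\|\xi(t)\|+\|BP_hW\|_{0,\eta}\le C\|BW\|_{0,\eta}\le C|J|^{1/2}\|Bv\|_{X^{1-b}}.
$$
For the projection error, (3.4) gives $\|(1-P_h)W(t)\|\le Ch\|Bv\|_{X^{1-b}}$ and
$$
\begin{aligned}
\|\langle A-\omega\rangle^b(1-P_h)\hat W(\zeta)\|&\le C(1+h|\omega|^b)\|B\hat W(\zeta)\|\\
&\le C\|B\hat W(\zeta)\|+Ch\|\langle A-\omega\rangle^bB\hat W(\zeta)\|.
\end{aligned}
$$
In the last step we used $|\omega|^b\le\langle A-\omega\rangle^b+A^b$, and $hA^b\le1$ on the range of $Q$. Integration in $\omega$ proves (3.18).

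Split $z$ at a frequency $N\le1/h$. Apply (3.17) to the high part and (3.18) to the low part. Since $s\le p+1$,
$$
\mathcal E(1_Jz)\le C_\eta N^{-s}\big(1+(|J|^{1/2}+h)h^pN^{p+1}\big). \tag{3.19}
$$
Taking $J=[0,T_1)$ and $N=h^{-p/(p+1)}$ proves the first claim.

For the second claim, write
$$
D_\theta U=1_{[0,\theta)}z+1_{[\theta,T_1)}D_\theta z.
$$
By (3.19) with $N=\theta^{-1/2}$, the first term contributes at most $C_\eta\theta^{s/2}\le C_\eta\theta^r$. By (3.17), the second contributes at most $C_\eta\theta^r$. $\square$

### 3.5 Discrete Bilinear Estimates

We now show that the two bounds of Lemma 3.5 make the error a small multiplier. For a cover of $M$ by sets $\Omega_i$ of diameter at most $C/N$, write
$$
\|y\|_{(N)}^2=\int\sum_i\|y(t)\|_{L^\infty(\Omega_i)}^2\,dt.
$$
Since $X^{1-b}\subset L^\infty L^2$,
$$
\|yv\|_{L^2}\le C\|y\|_{(N)}\|v\|_{X^{1-b}}. \tag{3.20}
$$
In three dimensions we need a better bound when $y$ varies slowly in time.

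**Lemma 3.6.** *Let $d=3$ and $m\ge1/2$. If $y$ has time frequencies $|\omega|\le2m^2$, then*
$$
\|yv\|_{L^2}\le C(m/N)^{1/2}\|y\|_{(N)}\|v\|_{X^{1-b}}.
$$

**Proof.** If $\psi$ has spatial frequencies in $[\lambda,\lambda+1]$, $\lambda\ge1$, then
$$
\|\psi\|_{L^2(\Omega)}^2\le C\operatorname{diam}(\Omega)\|\psi\|^2. \tag{3.21}
$$
For $\operatorname{diam}\Omega\ge1/\lambda$ this is proved in [18, Section 4]. For smaller sets it follows from the cluster bound $\|\psi\|_{L^\infty}\le C\lambda\|\psi\|$; see [18, (1.6)].

By (2.3) it suffices to treat $v=e^{-itA}\psi$. Let $\psi_n$ be the spectral component of $\psi$ with $nm^2\le A<(n+1)m^2$. Its frequencies meet at most $m+2$ unit intervals. Hence (3.21) and the Cauchy–Schwarz inequality give
$$
\|e^{-itA}\psi_n\|_{L^2(\Omega_i)}^2\le C(m/N)\|\psi_n\|^2.
$$
The time frequencies of the products $y\,e^{-itA}\psi_n$ have bounded overlap. Consequently,
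$$
\|yv\|_{L^2}^2\le C\sum_n\|y\,e^{-itA}\psi_n\|_{L^2}^2\le C(m/N)\|y\|_{(N)}^2\|\psi\|^2.\qquad\square
$$

**Lemma 3.7.** *Let $U$ be supported in $[0,T_1]$ with $\|U\|_{X^{s,b}}\le R$. Let $w$ be $V_h$-valued, and suppose that $e=w-U$ satisfies*
$$
\begin{aligned}
\|e\|_{b,\eta}+\|Bw\|_{0,\eta}&\le Rh^\alpha,\\
\|D_\theta e\|_{b,\eta}+\|BD_\theta w\|_{0,\eta}&\le R\theta^r\qquad(h^2\le\theta\le2).
\end{aligned} \tag{3.22}
$$
*Then $\|1_{t\le T_1}e\|_{\mathcal M}\le C_\eta Rh^{\kappa/2}$.*

**Proof.** Multiply $w$ and $U$ by $\exp(-\eta t)$. This changes the difference bounds by at most $C_\eta R\theta h^\alpha$. After normalization we may therefore assume the hypotheses with $R=1$ and unweighted norms, and it suffices to bound $\|e\|_{\mathcal M}$.

*Step 1: time frequencies.* For dyadic $1\le m\le1/h$, let $S_m$ be the projection onto $|\omega|\ge m^2/2$, and let $S_{1/2}$ be the identity. For $|\omega|\ge m^2/2$, the mean of $|1-\exp(i\omega\theta)|^2$ over $\theta\in[m^{-2},2m^{-2}]$ is bounded below. Thus (3.22) implies
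$$
\|S_me\|_{X^b}+\|BS_mw\|_{L^2}\le C\min(h^\alpha,m^{-2r})\le Ch^\kappa m^{-\sigma}. \tag{3.23}
$$

*Step 2: decomposition.* Let $e_N$ be the part of $Qe$ with spatial frequencies in $[N,2N)$. Summing over dyadic $1\le N\le1/h$, we have
$$
w-QU=\sum_NS_Ne_N+\sum_N(1-S_N)e_N+(1-Q)w.
$$
By Lemma 3.1 and (3.23), $\|S_Ne_N\|_{\mathcal M}\le Ch^\kappa$.

We claim that each remaining term $y$ satisfies
$$
\|S_my\|_{(N)}\le CN^{d/2-1}h^{\kappa-\epsilon}m^{-\sigma},\qquad1/2\le m\le N. \tag{3.24}
$$
For $y=(1-S_N)e_N$ we have $\langle A-\omega\rangle\ge N^2/2$ on the spectrum of $y$. Then (3.1) gives $\|S_my\|_{(N)}\le CN^{d/2-2b}\|S_me\|_{X^b}$, and (3.24) follows from (3.23) and $N^\epsilon\le h^{-\epsilon}$. For $y=(1-Q)w$, take $N$ to be the largest dyadic number not exceeding $1/h$, and use the mesh as the cover. Then (3.24) follows from (3.6) and (3.23).

*Step 3: summation.* If $d\le2$, apply (3.20) and (3.24) with $m=1/2$. If $d=3$, write
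$$
y=S_Ny+\sum_{1/2\le m<N}(S_m-S_{2m})y.
$$
Apply (3.20) to the first term and Lemma 3.6 to the others. The resulting constants are $Cm^{1/2-\sigma}h^{\kappa-\epsilon}$, $m\le N$, and here $\sigma>\sigma_M\ge1/2$. In both cases there are $O(|\log h|^2)$ terms in total, so
$$
\|(w-QU)v\|_{L^2}\le Ch^{\kappa-2\epsilon}\|v\|_{X^{1-b}}.
$$

*Step 4: interpolation.* The inverse inequality and (3.1) give $\|w-QU\|_{L^4L^\infty}\le Ch^{-d/2}$, and hence
$$
\|(w-QU)v\|_{L^2}\le Ch^{-3/2}\|v\|_{X^{1/4}}.
$$
We interpolate to $X^b$. The last bound receives the weight $\epsilon/(3/4-b)\le4\epsilon$, so (3.3) gives $\|w-QU\|_{\mathcal M}\le Ch^{\kappa/2}$. Finally, Lemma 3.1 gives $\|(1-Q)U\|_{\mathcal M}\le Ch^{s-\sigma}\le Ch^\kappa$. $\square$

**Theorem 3.1.** *For every $s>\sigma_M$ there is a constant $C$, independent of $h$, such that*
$$
\|E_h(t)P_h\phi\;E_h(t)P_h\psi\|_{L^2((0,1)\times M)}\le C\|\phi\|_s\|\psi\|. \tag{3.25}
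$$

**Proof.** We may assume that $s\le p+1$ and $\|\phi\|_s=1$. Take $b_0=\eta=1$ and $z=\chi e^{-itA}\phi$, where $\chi\in C_c^\infty(\mathbb R)$ equals one on $[0,1]$. Then (3.16) holds up to a constant.

With $U=1_{t\ge0}z$, we have $\Pi_hU=E_h(t)P_h\phi$ on $[0,1]$. Lemmas 3.1, 3.5, and 3.7 show that $\|1_{[0,1]}\Pi_hU\|_{\mathcal M}\le C$. It remains to apply (3.12) to $\psi$. $\square$

**Remark 3.1.** Letting $h\to0$ in (3.25) for smooth data, we recover (2.2) with $\sigma=s$. The discrete and continuous thresholds therefore coincide.

### 3.6 Error Estimates for the Nonlinear Problem

Let $u$ be an $H^s$ solution on $I\supset[0,T]$. Choose $\chi,\tilde\chi\in C_c^\infty(I)$ with $\chi=1$ on $[0,T]$ and $\tilde\chi=1$ on the support of $\chi$. Set $z=\chi u$ and $\tilde z=\tilde\chi u$, and choose $T_1$ so that $\chi=0$ for $t\ge T_1-2$. In this subsection constants may also depend on the cutoffs and on $\|\tilde z\|_{X^{s,b_0}}$.

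We first verify that the exact solution has the time regularity required in Lemma 3.5.

**Lemma 3.8.** *For $0<\theta\le2$ we have $\|D_\theta z\|_{X^{1-b}}\le C\theta^r$.*

**Proof.** The equation gives $Lz=-i\chi'\tilde z-\chi g(\tilde z)$. Since $|\omega|^r\le CA^r\langle A-\omega\rangle^r$ and $r\le\min(s/2,b_0)$,
$$
\|D_\theta(\chi'\tilde z)\|_{L^2}\le C\theta^r.
$$
Using $\chi D_\theta\tilde z=D_\theta z-(D_\theta\chi)\tilde z_\theta$, we also find
$$
|D_\theta(\chi g(\tilde z))|\le C(|\tilde z|+|\tilde z_\theta|)^2\big(|D_\theta z|+\theta|\tilde z_\theta|\big).
$$
Hence (3.2) and Lemma 3.1 yield
$$
\|LD_\theta z\|_{-b,\eta}\le C_\eta\theta^r+C\|D_\theta z\|_{b,\eta}.
$$
By (3.13),
$$
\|v\|_{b,\eta}\le\eta^{-\epsilon}\|Lv\|_{-b,\eta},\qquad\|v\|_{1-b,\eta}\le\|Lv\|_{-b,\eta}.
$$
All these norms are finite for $v=D_\theta z$. For a fixed large $\eta$, the first inequality absorbs the term $C\|D_\theta z\|_{b,\eta}$, and the second gives the claim in the weighted norm. The weight can be removed because $z$ has compact support. $\square$

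We can now prove the main result.

**Theorem 3.2.** *Let $\sigma_M<s\le p+1$, let $u$ be an $H^s$ solution of (2.1) on an open interval containing $[0,T]$, and let $u_h$ solve (2.4). There are $C$ and $h_0>0$, depending on $u$ only through $b_0$ and a bound for $\|\tilde\chi u\|_{X^{s,b_0}}$, such that*
$$
\sup_{0\le t\le T}\|u(t)-u_h(t)\|+\Big(\int_0^T|u_h|_j^2\,dt\Big)^{1/2}\le Ch^{sp/(p+1)}\qquad(h\le h_0).
$$

**Proof.** Let $U=1_{t\ge0}z$. We construct $u_h$ in the form $w=\Pi_hU+\xi$. With $e=w-U$, define
$$
f(\xi)=\chi\big(g(z+e)-g(z)\big),\qquad\Phi(\xi)=-G_hf(\xi).
$$
The parameters will be chosen in the order $\eta$, $R$, $h_0$.

Given $\eta$, Lemmas 3.5 and 3.8 provide $R\ge\|U\|_{X^{s,b}}$, independent of $h$, such that
$$
\mathcal E(U)\le Rh^\alpha,\qquad\mathcal E(D_\theta U)+\|D_\theta z\|_{b,\eta}\le R\theta^r\quad(h^2\le\theta\le2).
$$
Let $\mathcal S$ be the set of $V_h$-valued functions $\xi$ that vanish for $t<0$ and satisfy
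$$
\|\xi\|_Z\le Rh^\alpha,\qquad\|D_\theta\xi\|_Z\le R\theta^r\quad(h^2\le\theta\le2).
$$
This set is nonempty and complete in the norm of $Z$.

For $\xi\in\mathcal S$, the bounds (3.22) hold with $2R$. By Lemma 3.7 there is $h_0$, depending on $\eta$ and $R$, such that for $h\le h_0$ the function $Y=|z|+1_{t\le T_1}|e|$ satisfies
$$
\|Y\|_{\mathcal M}\le\|z\|_{\mathcal M}+1.
$$
The right hand side does not depend on $\eta$.

We have the pointwise bounds
$$
\begin{aligned}
|f(\xi)|&\le CY^2|e|,\\
|D_\theta f(\xi)|&\le C(Y+Y_\theta)^2\big(|D_\theta e|+|D_\theta z|+\theta|e_\theta|\big),\\
|f(\xi)-f(\xi')|&\le C(Y+Y')^2|\xi-\xi'|,
\end{aligned}
$$
where $Y'$ corresponds to $\xi'\in\mathcal S$. Apply (3.2) and (3.11), and note that $\theta\le2\theta^r$. With $\mu=C\eta^{b-1/2}(\|z\|_{\mathcal M}+1)^2$ we obtain
$$
\|\Phi(\xi)\|_Z\le2\mu Rh^\alpha,\qquad\|D_\theta\Phi(\xi)\|_Z\le7\mu R\theta^r,\qquad\|\Phi(\xi)-\Phi(\xi')\|_Z\le\mu\|\xi-\xi'\|_Z.
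$$
Choose $\eta$ so that $\mu\le1/7$. Since $f(\xi)$ vanishes for $t<0$ and $G_h$ is causal, $\Phi$ is a contraction of $\mathcal S$. Let $\xi$ be its fixed point.

Then $w=G_h(LU-f(\xi))$. On $[0,T]$ we have $z=u$ and $z+e=w$, so for $t<T$
$$
LU-f(\xi)=-i\delta_0u_0-1_{t\ge0}\,g(w).
$$
By (3.11), $w$ is locally bounded. It therefore solves (2.4) with initial value $P_hu_0$, and $w=u_h$ on $[0,T]$.

The second bound in (3.11) now gives
$$
\sup_{[0,T]}\|u-u_h\|\le C_\eta\big(\mathcal E(U)+\|f(\xi)\|_{-b,\eta}\big)\le Ch^\alpha.
$$
The bound on the jumps follows from (3.7) and $\|Bw\|_{0,\eta}\le2Rh^\alpha$. $\square$

**Remark 3.2.** By (2.5), the total loss of mass up to time $T$ is $O(h^{2\alpha})$.

**Remark 3.3.** On the circle the method also converges for every $u_0\in L^2$. By [3], $X^{3/8}\subset L^4$, and $u$ is locally in $X^{5/8}$. For $b=3/8$ we thus have $\|y\|_{\mathcal M}\le C\|y\|_{X^b}$, which replaces Lemma 3.7. Splitting $z$ at a frequency that tends to infinity slowly, (3.17) and (3.18) give $\mathcal E(U)\to0$. The same contraction argument applies in the ball $\|\xi\|_Z\le\mathcal E(U)$.

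## 4 Examples

### 4.1 Sharpness of the Order

The order in Theorem 3.2 cannot be improved on any admissible family of meshes of a closed manifold.

**Theorem 4.1.** *Let $M$ be closed, let $\sigma_M<s\le p+1$, and let $\delta>0$ be small enough. For every sufficiently small $h$ there is $u_0$ with $\|u_0\|_s=\delta$ such that*
$$
\sup_{0\le t\le1}\|u(t)-u_h(t)\|\ge c\,\delta\,h^{sp/(p+1)},
$$
*where $c>0$ is independent of $h$.*

**Proof.** By (2.5) and (3.7) there is $C_0$ such that $\int_0^1\|Bu_h\|^2\le C_0\|u_0\|^2$ for all data. By Weyl's law, $A$ has an eigenvalue $\lambda\le h^{-2}$ with
$$
4C_0\le h^{2p}\lambda^{p+1}\le8C_0.
$$
Let $\phi$ be a normalized eigenfunction for $\lambda$, and take $u_0=\delta\lambda^{-s/2}\phi$. Since $\|Bu_h\|^2\ge4C_0|(u_h,\phi)|^2$, there is $t_*\in[0,1]$ with
$$
|(u_h(t_*),\phi)|\le\tfrac12\|u_0\|.
$$

For the exact solution, the small data bound and Lemma 3.1 give $\|1_{[0,1]}u\|_{\mathcal M}\le C\delta$. By (3.2) and (3.13) with $\eta=1$, the function $u-e^{-itA}u_0$ agrees on $[0,1]$ with a function whose $X^{1-b}$ norm is at most $C\delta^2\|1_{[0,1]}u\|_{X^b}$. For small $\delta$ this first gives $\|1_{[0,1]}u\|_{X^b}\le C\|u_0\|$, and then
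$$
\sup_{[0,1]}\|u-e^{-itA}u_0\|\le\tfrac14\|u_0\|.
$$
Hence $|(u(t_*),\phi)|\ge\frac34\|u_0\|$. The error at $t_*$ is at least $\frac14\delta\lambda^{-s/2}\ge c\,\delta h^\alpha$. $\square$

### 4.2 The Method Without Stabilization

Theorem 3.1 is false for $\gamma=0$, by the mechanism identified in [13]. Consider linear elements on a uniform mesh of the circle, where $\sigma_M=0$. The discrete eigenfunctions $I_he^{ikx}$ have eigenvalues $1+h^{-2}\Lambda(kh)$, with
$$
\Lambda(\xi)=\frac{6(1-\cos\xi)}{2+\cos\xi}.
$$
This function has an inflection point $\xi_0\in(0,\pi)$. Let $\phi=\psi$ be the sum of the $n\sim h^{-1/3}$ modes with $|k-\xi_0/h|\le ch^{-1/3}$, where $c$ is small.

On this range the eigenvalues are affine in $k$ up to an error $O(c^3)$. For $0\le t\le1$ the discrete solution therefore has modulus at least $c'n$ on a set of measure at least $c'/n$. The left hand side of (3.25) is bounded below by a multiple of $n^{3/2}$, whereas $\|\phi\|_s\|\psi\|\le Ch^{-s}n$ for $0\le s\le1$. Thus (3.25) fails for $0<s<1/6$.
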